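\documentclass{amsart}

\usepackage{amssymb}
\usepackage{amsmath}

\newcommand{\Ol}{{\mathcal O}}
\newcommand{\I}{{\mathcal I}}
\newcommand{\f}{\varphi}
\newcommand{\ep}{\varepsilon}
\newcommand{\pu}{{\mathbb P^1}}
\newcommand{\proj}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cone}{\overline{\mathrm{NE}}}
\DeclareMathOperator{\loc}{Locus}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\pic}{Pic}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Extremal rays are spanned by smooth rational curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every $K$-negative extremal ray of a complex projective manifold,
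or of a projective variety with Gorenstein terminal singularities, is spanned by
a smooth rational curve. If the contraction of the ray is birational, each of its
nontrivial fibers contains such a curve.
\end{abstract}
\maketitle

\section{Introduction}

A {\sf rational curve} on a complex projective variety $X$ is the image of a
nonconstant morphism $\pu \to X$; it is {\sf smooth} if it is itself isomorphic
to $\pu$.

If $X$ is smooth, Mori's Cone Theorem \cite{Mo} says that every extremal ray of
$\cone(X)$ on which $K_X$ is negative is spanned by a rational curve. These curves
are found as components of degenerate cycles, so the construction gives no control on
their singularities. It is natural to ask whether they can be chosen smooth and, to
begin with, whether a manifold whose canonical bundle is not nef has to contain a
copy of $\pu$.

The answer is positive for surfaces. It is positive for rays of fiber type in every
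dimension, because Fano manifolds are rationally connected (\cite{Cam}, \cite{KoMiMo}).
For birational rays it follows from the classification of the contraction, when one
is available: this is the case for threefolds \cite{Mo}, for contractions with
one-dimensional fibers \cite{An}, for small contractions of fourfolds \cite{Kasm} and
for isolated two-dimensional fibers \cite{AW2}. Moreover, Kebekus \cite{Ke} showed that
few curves of minimal degree through a general point can be singular. His theorem gives no
information when there are only finitely many such curves, as typically happens on the
exceptional divisor of a ray of length one. As far as we know, the question has remained
open in general.

The difficulty is that the curves of a birational ray cannot leave the exceptional
locus, which may be singular and even nonnormal. On a singular variety, having many
rational curves is not enough: there are rational surfaces with quotient singularities
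which contain no smooth rational curve, and those whose canonical divisor is not
pseudoeffective have been classified by Zhuang \cite{Zh}.

In this paper we answer the question in every dimension.

\begin{theorem}\label{main}
Let $X$ be a smooth complex projective variety or, more generally, a projective variety
with Gorenstein terminal singularities. Then every $K_X$-negative extremal ray of
$\cone(X)$ is spanned by a smooth rational curve.

The same holds if $X$ has Gorenstein canonical singularities, except possibly for the
rays whose contraction has a singular del Pezzo surface as its general fiber.
\end{theorem}

In particular, a projective manifold which contains no copy of $\pu$ has nef canonical
bundle, and the cone of curves of a Fano manifold is generated by finitely many smooth
rational curves. The exception in the second statement does occur. The first statement
fails for the extremal rays of a klt pair, already on smooth threefolds.

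For birational rays, theorem \ref{main} is the case $B=0$, $L=-K_X$ of the following
result on single fibers.

\begin{theorem}\label{fibers}
Let $(X,B)$ be a projective klt pair, $\f:X \to Y$ a contraction and $L$ a $\f$-ample
Cartier divisor such that $-(K_X+B+L)$ is $\f$-nef and $\f$-big. Then every fiber of
$\f$ of positive dimension contains a smooth rational curve.
\end{theorem}

To prove it we replace the fiber with a minimal log canonical center $T$ contained in
it, which is a normal log Fano variety. Lifting sections from non-klt loci is a
well-known tool in the study of contractions (see \cite{Kasm}, \cite{AW1}); here we apply
it to the relatively \emph{negative} divisor $-L$, and deduce that $T$ cannot be a point.
If $\dim T \le 2$ we find the curve directly. If $\dim T \ge 3$ we use the existence of
very free rational curves in the smooth locus of a klt Fano variety, proved in a recent
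preprint by Chen and Tseng \cite{CT}.

This argument does not bound the degree of the curve, and we do not prove that Mori's
inequality $-K_X \cdot C \le \dim X+1$ can always be achieved by a smooth curve. Using
families of rational curves we obtain it for all the birational rays of a manifold
except the divisorial ones of length one.

\begin{theorem}\label{degree}
Let $X$ be a smooth projective variety of dimension $n$ and let $R$ be a
$K_X$-negative extremal ray whose contraction is birational. Let $V$ be a locally unsplit
family of rational curves with class in $R$. Then the general curve $C$ of $V$ is
smooth, unless $\loc(V)$ is a divisor $E$, only finitely many curves of $V$ pass through
a general point of $E$, and $K_X \cdot C = E \cdot C=-1$.

If $R$ is not a divisorial ray of length one, then the length of $R$ is attained by a
smooth rational curve, and through a general point of each component of the exceptional
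locus there passes a smooth rational curve with class in $R$ and anticanonical degree at
most $n-1$.
\end{theorem}

Section two recalls the results on contractions, log canonical centers and rational curves
that we need, and section three contains the examples which show that our assumptions
cannot be dropped. In section four we find smooth rational curves on log Fano varieties.
Theorems \ref{fibers} and \ref{main} are proved in section five, and theorem
\ref{degree} in section six.

\section{Background material}

We work over $\mathbb C$. For singularities of pairs we follow \cite{KM}; boundaries
are effective $\Q$-divisors. A variety with canonical singularities is {\sf Gorenstein}
if its canonical divisor is Cartier.

\subsection{Extremal contractions}

A {\sf contraction} is a surjective morphism with connected fibers $\f:X \to Y$ between
normal projective varieties. A $\Q$-Cartier divisor $N$ on $X$ is {\sf $\f$-big} if
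there is an effective $\Q$-Cartier $\Q$-divisor $G$ such that $N-G$ is $\f$-ample. By
the relative Kodaira lemma this amounts to bigness on the generic fiber; in particular,
if $\f$ is birational then every $\Q$-Cartier divisor is $\f$-big.

If $X$ is klt and $R$ is a $K_X$-negative extremal ray of $\cone(X)$, there is a
contraction $\f_R$ which contracts exactly the curves with class in $R$, and $-K_X$ is
$\f_R$-ample (Theorem 3.7 in \cite{KM}). The ray is {\sf of fiber type} if $\f_R$ is not
birational.

Suppose that $X$ is smooth and $\f_R$ is birational. If the exceptional locus contains a
prime divisor $E$, then it is equal to $E$ and $E$ is negative on $R$; in this case $R$
is called {\sf divisorial}. Every component of the exceptional locus is covered by
rational curves with class in $R$ and bounded anticanonical degree \cite{Kalen}. The
{\sf length} of $R$ is the least anticanonical degree of a rational curve with class
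in $R$.

\subsection{Log canonical centers}

\begin{definition}
Let $(X,\Delta)$ be a log canonical pair. A {\sf log canonical center} is the image in
$X$ of a divisor over $X$ with discrepancy $-1$. It is {\sf minimal} if it contains no
other log canonical center.
\end{definition}

We will use two properties of minimal centers. The first is due to Ambro \cite{Am} and
Fujino \cite{Fu}. The second is Kawamata's subadjunction \cite{Kasub}, in the form given
by Fujino and Gongyo (Theorem 4.1 in \cite{FG}).

\begin{theorem}\label{centers}
Let $(X,\Delta)$ be a projective log canonical pair and let $T$ be a minimal log
canonical center, with its reduced structure.
\begin{itemize}
\item[(a)] If $D$ is a Cartier divisor and $D-(K_X+\Delta)$ is ample, then
$H^i(X,\I_T \otimes \Ol_X(D))=0$ for every $i>0$.
\item[(b)] $T$ is normal, and there is an effective $\Q$-divisor $\Delta_T$ such that
$(T,\Delta_T)$ is klt and $(K_X+\Delta)_{|T} \sim_\Q K_T+\Delta_T$.
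\end{itemize}
\end{theorem}

\subsection{Families of rational curves}

Here we use the notation of \cite{Kob}.

\begin{definition}
A {\sf family of rational curves} on $X$ is an irreducible component $V$ of
$\mathrm{RatCurves}^n(X)$. It comes with a $\pu$-bundle $\pi:U \to V$ and an evaluation
morphism $e:U \to X$. We denote by $\loc(V)$ the closure of $e(U)$, and we put
$U_x=e^{-1}(x)$. The family is {\sf locally unsplit} if $U_x$ is proper, hence
projective, for a general $x \in \loc(V)$.
\end{definition}

The restriction of $e$ to a fiber of $\pi$ is the normalization of the corresponding
curve, and each curve corresponds to finitely many points of $V$. Since being a closed
embedding is an open condition, either the general curve of $V$ is smooth or all the
curves of $V$ are singular. We put
$$p(V)=\dim V+1-\dim \loc(V);$$
this is the dimension of every component of $U_x$, for a general $x \in \loc(V)$.

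The next estimates are the ones behind the inequality of Ionescu and Wi\'sniewski
(\cite{Io}, \cite{Wi}).

\begin{proposition}\label{count}
Let $X$ be a smooth projective variety of dimension $n$, $V$ a family of rational
curves, $C$ a curve of $V$ and $r$ the codimension of $\loc(V)$. Then
\begin{itemize}
\item[(a)] $p(V) \ge -K_X \cdot C+r-2$;
\item[(b)] if $\loc(V)$ is a divisor $E$, then $p(V) \ge -(K_X+E) \cdot C-2$;
\item[(c)] if $V$ is locally unsplit, then $p(V) \le n-r-1$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $f:\pu \to X$ be the normalization of a general curve of $V$, so that
$\Hom(\pu,X)$ has dimension $\dim V+3$ at $[f]$. This dimension is at least
$-K_X \cdot C+n$ by II.1.2 in \cite{Kob}, which gives (a).

In case (b), $E$ is a local complete intersection and $f(\pu)$ meets its smooth locus.
By II.1.3 in \cite{Kob} the subscheme $\Hom(\pu,E) \subset \Hom(\pu,X)$ has dimension at
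least $-K_E \cdot C+n-1$ at $[f]$, and we conclude by adjunction.

Finally, if $U_x$ is proper then, by bend and break (II.5.5 in \cite{Kob}), only finitely
many curves of $V$ join $x$ to a given second point. So the curves through a general $x$ sweep
out a subset of $\loc(V)$ of dimension $p(V)+1$, and (c) follows.
\end{proof}

\subsection{Rational curves on singular Fano varieties}

A morphism $f:\pu \to Z$ to a smooth quasiprojective variety is {\sf very free} if
$f^*T_Z$ is ample.

\begin{proposition}[II.3.7 and II.3.14 in \cite{Kob}]\label{general}
Let $f:\pu \to Z$ be very free and let $Z' \subset Z$ be a closed subset of codimension
at least two. Then a general deformation of $f$ avoids $Z'$ and, if $\dim Z \ge 3$, it
is an embedding.
\end{proposition}

\begin{theorem}[Corollary 6.2 in \cite{CT}]\label{veryfree}
Let $Z$ be a projective klt variety of positive dimension such that $-K_Z$ is ample.
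Then there is a very free morphism from $\pu$ to the smooth locus of $Z$.
\end{theorem}

For smooth $Z$ this is proved in \cite{Cam} and \cite{KoMiMo}, for surfaces in
\cite{KeMc} and for terminal threefolds in \cite{JLR}; see also \cite{Xu} for free curves.
We use theorem \ref{veryfree} only in the proof of proposition \ref{three}.

\section{Examples}

All our examples come from the threefold
$$W=\{w^2=z^3+xy^5+ux^5+u^6\} \subset \proj(1,1,1,2,3),$$
where $x,y,u$ have weight one, $z$ has weight two and $w$ has weight three. The plane
sextic $xy^5+ux^5+u^6=0$ is smooth and $W$ avoids the two singular points of the ambient
space, so $W$ is a smooth del Pezzo threefold of degree one. Thus $\pic(W)$ is generated
by $H=\Ol_W(1)$, with $-K_W=2H$ and $H^3=1$.

\medskip
\noindent{\bf a.} \quad Let $S=\{u=0\} \subset W$. Its only singular point is
$(1:0:0:0:0)$, with local equation $w^2=z^3+y^5$, and $-K_S=H_{|S}$. So $S$ is a del Pezzo
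surface with a point of type $E_8$. It is known that $S$ contains no smooth rational
curve (see \cite{Zh}); we recall the reason.

The open set $\{y \neq 0\} \subset S$ is an affine plane with coordinates $z,w$, and its
complement is an irreducible and reduced member of $|-K_S|$. Hence the class group of
$S$ is generated by $K_S$. Every curve $C \subset S$ is therefore a Cartier divisor in
$|-kK_S|$ for some $k \ge 1$, and
$$2p_a(C)-2=k(k-1) \ge 0.$$
So the exception in theorem \ref{main} occurs.

\medskip
\noindent{\bf b.} \quad Let $X$ be the blow-up of $W$ along the smooth elliptic curve
$\{u=x-y=0\}$. The pencil spanned by $u$ and $x-y$ defines a morphism $\f:X \to \pu$,
which is the contraction of a $K_X$-negative extremal ray and has $S$ as a fiber. So a
special fiber of a fiber type contraction of a manifold may contain no smooth rational
curve. Taking $B=0$ and $L=-K_X$, we see that bigness is needed in theorem \ref{fibers}.

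\medskip
\noindent{\bf c.} \quad The system $|-2K_S|$ is base point free, so its general member
$\Gamma$ is a smooth curve contained in the smooth locus of $S$. Let $\sigma:X \to W$ be
the blow-up of $\Gamma$, with exceptional divisor $E$, and let $S' \simeq S$ be the
strict transform of $S$. Then
$$-K_X=2\sigma^*H-E=\sigma^*H+S'.$$
The first expression shows that $K_X$ is trivial on $S'$. The second shows that $-K_X$ is
big, and positive on every curve not contained in $S'$, since $S'$ has degree one on the
curves contracted by $\sigma$.

So $X$ is a smooth weak Fano threefold of Picard number two, and $\cone(X)$ has an extremal
ray $R$ whose curves are exactly the ones contained in $S'$. None of them is smooth and
rational. As $S'$ is negative on $R$, this is a negative extremal ray for the klt pair
$(X,\ep S')$, where $0<\ep \ll 1$. Hence theorem \ref{main} does not extend to pairs, and
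in theorem \ref{fibers} it is not enough to assume that $-(K_X+B)$ is $\f$-ample.

\section{Smooth rational curves on log Fano varieties}

\begin{proposition}\label{three}
Let $(T,\Delta)$ be a projective klt pair such that $-(K_T+\Delta)$ is ample. If
$\dim T \ge 3$, then $T$ contains a smooth rational curve.
\end{proposition}

\begin{proof}
We first pass, in the standard way, to the anticanonical model of $T$. Adding to
$\Delta$ a general effective $\Q$-divisor which is $\Q$-linearly equivalent to
$-(K_T+\Delta)$, and taking a small $\Q$-factorialization $T_1 \to T$ (Corollary 1.4.3
in \cite{BCHM}), we obtain a klt pair $(T_1,\Theta)$ with $\Theta$ big and
$K_{T_1}+\Theta \sim_\Q 0$. For a small rational $\ep>0$ the pair $(T_1,(1+\ep)\Theta)$
is klt and
$$K_{T_1}+(1+\ep)\Theta \sim_\Q \ep\Theta$$
is big. By Theorem 1.2 in \cite{BCHM} this pair has a log canonical model
$(Z,(1+\ep)\Theta_Z)$, which is again klt. Since $K_Z+\Theta_Z \sim_\Q 0$, the divisor
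$-K_Z$ is $\Q$-Cartier and ample, and $Z$ is klt.

The birational map $h:Z \dashrightarrow T$ contracts no divisor. So there is an open
subset $Z^0$ of the smooth locus of $Z$, whose complement in $Z$ has codimension at least
two, on which $h$ is defined and quasi-finite. As $T$ is normal, $h_{|Z^0}$ is an open
immersion by Zariski's main theorem.

By theorem \ref{veryfree} and proposition \ref{general} there is an embedding
$\pu \to Z^0$. Its composition with $h$ is an embedding of $\pu$ in $T$.
\end{proof}

Example {\bf a} shows that the proposition is false for surfaces. To include them we need
a lower bound on the anticanonical divisor.

\begin{proposition}\label{logfano}
Let $(T,\Delta)$ be a projective klt pair of positive dimension, and let $L$ be an ample
Cartier divisor such that $-(K_T+\Delta+L)$ is ample. Then $T$ contains a smooth rational
curve.
\end{proposition}

\begin{proof}
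If $\dim T=1$, then $T$ is a smooth curve with $\deg K_T<0$, so $T \simeq \pu$. If
$\dim T \ge 3$ we apply proposition \ref{three}.

Assume that $\dim T=2$. Let $\mu:S \to T$ be the minimal resolution and put $M=\mu^*L$.
We have
$$(K_S+M) \cdot M=(K_T+L) \cdot L \le (K_T+\Delta+L) \cdot L<0.$$
Since $M$ is nef, $K_S+M$ is not nef, and by the Cone Theorem it is negative on some
$K_S$-negative extremal ray. This ray is not spanned by a $(-1)$-curve, because such a
curve would have degree zero with respect to $M$ and would be contracted by $\mu$,
against minimality. Hence $S$ is either $\proj^2$ or a $\pu$-bundle over a smooth curve.

If $\mu$ is an isomorphism we take a line or a fiber. Otherwise $\mu$ contracts a curve
$C_0$, which is rational because $T$ has rational singularities. Since $C_0^2<0$, the
surface $S$ is a $\pu$-bundle and $C_0$ dominates its base. So $S$ is a Hirzebruch surface,
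$C_0$ is its negative section and $\mu$ is an isomorphism outside $C_0$. A section
disjoint from $C_0$ gives the required curve.
\end{proof}

\section{The fibers of a contraction}

We can now prove our main results.

\begin{proof}[Proof of theorem \ref{fibers}]
Put $N=-(K_X+B+L)$, and let $F=\f^{-1}(y)$ be a fiber of positive dimension.

\medskip
{\bf Step 1.} \quad We can assume that $N$ is $\f$-ample and that $\dim Y>0$.

\smallskip
Let $G$ be an effective $\Q$-Cartier $\Q$-divisor such that $N-G$ is $\f$-ample. For a
small rational $\ep>0$ the pair $(X,B+\ep G)$ is klt, and
$$N-\ep G=(1-\ep)N+\ep(N-G)$$
is $\f$-ample. So we may replace $B$ with $B+\ep G$. If $Y$ is a point, the theorem now
follows from proposition \ref{logfano}.

\medskip
{\bf Step 2.} \quad Let $H$ be a very ample divisor on $Y$. There are a rational number
$c>0$ and a log canonical pair $(X,\Delta)$ with $\Delta \sim_\Q B+c\f^*H$, which is not
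klt and has all its log canonical centers in $F$.

\smallskip
Let $\mu:X' \to X$ be a log resolution of $(X,B)$ and of the ideal
$\mathfrak m_y \cdot \Ol_X$, and write
$$K_{X'}+\sum b_iE_i=\mu^*(K_X+B), \qquad
\mathfrak m_y \cdot \Ol_{X'}=\Ol_{X'}\Big(-\sum a_iE_i\Big).$$
We have $b_i<1$ for every $i$. The $a_i$ are nonnegative and not all zero, and $a_i>0$
implies $\mu(E_i) \subset F$. Put
$$c=\min_{a_i>0}\frac{1-b_i}{a_i}.$$
Choose an integer $k>c$ and general members $H_1, \dots, H_k$ of $|H|$ passing through
$y$. Since $\mathfrak m_y \otimes \Ol_Y(H)$ is globally generated, we have
$\mu^*\f^*H_j=\sum a_iE_i+M_j$, where the $M_j$ are general members of a base point free
system. For $\Delta=B+\frac ck\sum \f^*H_j$ we get
$$\mu^*(K_X+\Delta)=K_{X'}+\sum (b_i+ca_i)E_i+\frac ck \sum M_j.$$
By Bertini's theorem $\sum E_i+\sum M_j$ has simple normal crossings. All the coefficients
are at most one, at least one of them is equal to one, and this happens only for divisors
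$E_i$ with $a_i>0$. So $(X,\Delta)$ has the required properties.

\medskip
{\bf Step 3.} \quad A minimal log canonical center $T$ of $(X,\Delta)$ has positive
dimension.

\smallskip
Consider the Cartier divisor $D=m\f^*H-L$. Since $N$ is $\f$-ample,
$$D-(K_X+\Delta) \sim_\Q N+(m-c)\f^*H$$
is ample for a large integer $m$. By theorem \ref{centers} (a) the restriction map
$$H^0(X,\Ol_X(D)) \longrightarrow H^0(T,\Ol_T(D))$$
is surjective.

Suppose that $T$ is a point $x$. Then some section of $\Ol_X(D)$ does not vanish at $x$,
so $D \cdot C \ge 0$ for every irreducible curve $C$ through $x$. But $F$ is connected and
has positive dimension, so it contains such a curve $C$, and
$D \cdot C=-L \cdot C<0$, a contradiction.

\medskip
{\bf Final step.} \quad By theorem \ref{centers} (b), $T$ is normal and there is a klt
pair $(T,\Delta_T)$ with $K_T+\Delta_T \sim_\Q (K_X+\Delta)_{|T}$. As $T \subset F$, the
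divisor $\f^*H$ is trivial on $T$, so
$$-(K_T+\Delta_T+L_{|T}) \sim_\Q N_{|T}.$$
Both $N_{|T}$ and $L_{|T}$ are ample. By step 3 and proposition \ref{logfano} the closed
subvariety $T \subset F$ contains a smooth rational curve.
\end{proof}

\begin{proof}[Proof of theorem \ref{main}]
Let $X$ have Gorenstein canonical singularities, and let $\f:X \to Y$ be the contraction
of a $K_X$-negative extremal ray. We have to find a smooth rational curve in a fiber
of $\f$.

If $\f$ is birational we apply theorem \ref{fibers} with $B=0$ and $L=-K_X$. This is
allowed because $L$ is Cartier and $\f$-ample, and the zero divisor is $\f$-nef and
$\f$-big.

If $\f$ is of fiber type, its general fiber $F$ is a variety of positive dimension with
canonical singularities, and $-K_F=(-K_X)_{|F}$ is ample. If $\dim F=1$ then
$F \simeq \pu$. If $\dim F \ge 3$ we apply proposition \ref{three}. If $F$ is a smooth
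surface, then it is $\proj^2$ or $\pu \times \pu$, or else it contains a $(-1)$-curve.

The only case left is that of a singular del Pezzo surface. It does not occur if $X$ is
terminal, because then the singular locus of $X$ has codimension at least three and does
not meet a general fiber of dimension two.
\end{proof}

\section{Curves of minimal degree}

In this last section we prove theorem \ref{degree}. The following lemma is due to Kebekus
(Theorem 3.3 in \cite{Ke}). We apply it to families whose locus may be nonnormal, and for
the reader's convenience we give a proof along the lines of his.

\begin{lemma}\label{singular}
Let $V$ be a locally unsplit family of rational curves on a projective variety $X$, and
assume that all the curves of $V$ are singular. Then $p(V) \le 1$. If some line bundle $L$
on $X$ has degree one on the curves of $V$, then $p(V)=0$.
\end{lemma}

\begin{proof}
Let $f:\pu \to X$ be the restriction of $e$ to a fiber of $\pi$. Call a subscheme
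$\Sigma \subset \pu$ of length two {\sf collapsed} if $f_{|\Sigma}$ factors through a
reduced point. Thus $\Sigma$ is either a pair of points with the same image, or
$\Sigma=2q$ with $df(q)=0$. This is a closed condition in families. There are finitely
many collapsed subschemes, and at least one since $f(\pu)$ is singular. We call
{\sf special} the following points of $\pu$.
\begin{itemize}
\item[(i)] The points of the collapsed subschemes.
\item[(ii)] For each $q$ with $df(q)=0$, the barycenter of the divisor $f^*A$ on the affine
line $\pu \setminus \{q\}$, where $A$ is a member of a fixed very ample system on $X$ and
$f(q) \not\in A$. This point does not depend on $A$. Indeed, if $z$ is a coordinate with
$z(q)=\infty$, the quotient of the equations of two such divisors pulls back to a multiple of
$$\frac{\prod (z-a_i)}{\prod (z-a'_i)}=1-\Big(\sum a_i-\sum a'_i\Big)z^{-1}+\cdots,$$
and its differential vanishes at $q$.
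\item[(iii)] If $L$ is given, for each collapsed $\Sigma$, the zero of the section of $f^*L$
whose restriction to $\Sigma$ is the pull-back of a generator of $L$ at $f(\Sigma)$. This
section exists and is unique up to scalars, since
$H^0(\pu,f^*L) \to H^0(\Sigma,f^*L)$ is an isomorphism. Its zero lies outside $\Sigma$.
\end{itemize}

The special points form a constructible subset of $U$ with finite fibers over $V$. So, if
$V' \subset V$ is closed and irreducible, they are not dense in $\pi^{-1}(V')$. Counting
dimensions we see that, for a general $x \in \loc(V)$, the general point of every
component of $U_x \cap \pi^{-1}(V')$ is not special. We fix $x$ such that $U_x$ is
projective of dimension $p(V)$, and such that this holds for $V'=V$ and for every
component $V'$ of the closed set of curves for which $f$ is not an immersion.

Let $B$ be a smooth projective curve with a nonconstant morphism to $U_x$, whose general
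point is not special, and let $S=U \times_V B$. We claim that
\begin{equation}\tag{$*$}
\text{any two sections of $S \to B$ which consist of special points meet.}
\end{equation}
The morphism $B \to U_x$ defines a section $\tau$ of $S$ which is contracted to $x$. The
image of $S$ in $X$ is a surface, so $\tau^2<0$ by the Hodge index theorem. Sections
$\sigma$, $\sigma'$ consisting of special points are different from $\tau$. Writing
$\sigma \equiv \tau+a\ell$ and $\sigma' \equiv \tau+a'\ell$, where $\ell$ is a fiber, we
get $a,a' \ge -\tau^2$ by intersecting with $\tau$. Hence
$\sigma \cdot \sigma'=\tau^2+a+a'>0$, and $(*)$ follows.

\medskip
{\bf Step 1.} \quad Only finitely many points of $U_x$ lie on fibers of $\pi$ on which $e$
is not an immersion.

\smallskip
Otherwise we can choose $B$ as above so that no fiber of $S$ is immersed. After a finite
base change there is a section $\sigma$ along which $df$ vanishes. The corresponding
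barycenters (ii) form a section, since locally on $B$ they can be computed with a fixed
divisor $A$. This section is disjoint from $\sigma$, contradicting $(*)$.

\medskip
{\bf Step 2.} \quad Conclusion.

\smallskip
Assume that $p(V) \ge 1$ and choose $B$ as above. After a finite base change there are
sections $\sigma$ and $\sigma'$, possibly equal, such that the divisor $\sigma+\sigma'$
cuts a collapsed subscheme on every fiber of $S$.

If $p(V) \ge 2$, we can take $B$ to cover a general complete intersection curve in a
component of $U_x$, which avoids the finite set of step 1. Then all the fibers of $S$ are
immersed, so $\sigma$ and $\sigma'$ are disjoint, contradicting $(*)$.

If $L$ is given, then locally on $B$ the pull-back to $\sigma+\sigma'$ of a local generator
of $L$ extends uniquely to a section of the pull-back of $L$ to $S$. Hence the points (iii)
associated to $\sigma+\sigma'$ form a section of $S$. It is disjoint from $\sigma$, and we
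again contradict $(*)$.
\end{proof}

\begin{proof}[Proof of theorem \ref{degree}]
Put $d=-K_X \cdot C$, and let $r \ge 1$ be the codimension of $\loc(V)$. Assume that the
general curve of $V$ is singular. By proposition \ref{count} (a) and lemma \ref{singular}
we have
$$d+r-2 \le p(V) \le 1.$$
If $d=1$, the second part of the lemma applies to $L=-K_X$, so $p(V)=0$ and $r=1$.
Otherwise $d=2$, $r=1$ and $p(V)=1$. In both cases $p(V)=d-1$ and $\loc(V)$ is the
exceptional divisor $E$ of $R$.

Proposition \ref{count} (b) now gives $-E \cdot C \le 1$, so $E \cdot C=-1$. Applying lemma
\ref{singular} to $L=\Ol_X(-E)$ we get $p(V)=0$, hence $d=1$. This proves the first
statement.

Assume now that $R$ is not a divisorial ray of length one. Then the general curve of every
locally unsplit family in $R$ is smooth. If rational curves with class in $R$ degenerate
to a reducible or nonreduced cycle, its components are rational curves with class in $R$
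and smaller anticanonical degree. So a family whose degree is the length of $R$ is proper,
and the length is attained by a smooth curve.

Finally, let $Z$ be a component of the exceptional locus. There are finitely many families
with class in $R$ and bounded anticanonical degree, and the locus of each of them is
contained in the exceptional locus. So some family in $R$ has locus $Z$; let $V$ be one of
least degree. No rational curve in $R$ of smaller degree passes through a general point
of $Z$, hence $V$ is locally unsplit and its general curve $C$ is smooth. By proposition
\ref{count} (a) and (c), if $r$ is the codimension of $Z$, we have
$$-K_X \cdot C \le p(V)+2-r \le n+1-2r \le n-1. \qedhere$$
\end{proof}

\begin{remark}
Theorem \ref{degree} does not depend on theorem \ref{veryfree}, and neither does theorem
\ref{fibers} for fibers of dimension at most two. We do not know whether a divisorial ray
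of length one on a manifold always contains a smooth rational curve of anticanonical
degree one.
\end{remark}

\begin{thebibliography}{99}

\bibitem{Am} F.~Ambro, \emph{Quasi-log varieties}, Proc. Steklov Inst. Math.
\textbf{240} (2003), 214--233.

\bibitem{An} T.~Ando, \emph{On extremal rays of the higher dimensional varieties},
Invent. Math. \textbf{81} (1985), 347--357.

\bibitem{AW1} M.~Andreatta and J.~A.~Wi\'sniewski, \emph{A note on nonvanishing and
applications}, Duke Math. J. \textbf{72} (1993), 739--755.

\bibitem{AW2} M.~Andreatta and J.~A.~Wi\'sniewski, \emph{On contractions of smooth
varieties}, J. Algebraic Geom. \textbf{7} (1998), 253--312.

\bibitem{BCHM} C.~Birkar, P.~Cascini, C.~D.~Hacon and J.~McKernan, \emph{Existence of
minimal models for varieties of log general type}, J. Amer. Math. Soc. \textbf{23}
(2010), 405--468.

\bibitem{Cam} F.~Campana, \emph{Connexit\'e rationnelle des vari\'et\'es de Fano}, Ann.
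Sci. \'Ecole Norm. Sup. \textbf{25} (1992), 539--545.

\bibitem{CT} J.-C.~Chen and H.-H.~Tseng, \emph{Rational curves on Campana orbifolds},
preprint (2026), arXiv:2611.15191.

\bibitem{Fu} O.~Fujino, \emph{Fundamental theorems for the log minimal model program},
Publ. Res. Inst. Math. Sci. \textbf{47} (2011), 727--789.

\bibitem{FG} O.~Fujino and Y.~Gongyo, \emph{On canonical bundle formulas and
subadjunctions}, Michigan Math. J. \textbf{61} (2012), 255--264.

\bibitem{Io} P.~Ionescu, \emph{Generalized adjunction and applications}, Math. Proc.
Cambridge Philos. Soc. \textbf{99} (1986), 457--472.

\bibitem{JLR} E.~Jovinelly, B.~Lehmann and E.~Riedl, \emph{Finding large families of
rational curves through Bend-and-Break}, preprint (2026), arXiv:2608.27696.

\bibitem{Kasm} Y.~Kawamata, \emph{Small contractions of four dimensional algebraic
manifolds}, Math. Ann. \textbf{284} (1989), 595--600.

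\bibitem{Kalen} Y.~Kawamata, \emph{On the length of an extremal rational curve}, Invent.
Math. \textbf{105} (1991), 609--611.

\bibitem{Kasub} Y.~Kawamata, \emph{Subadjunction of log canonical divisors, II}, Amer. J.
Math. \textbf{120} (1998), 893--899.

\bibitem{Ke} S.~Kebekus, \emph{Families of singular rational curves}, J. Algebraic Geom.
\textbf{11} (2002), 245--256.

\bibitem{KeMc} S.~Keel and J.~McKernan, \emph{Rational curves on quasi-projective
surfaces}, Mem. Amer. Math. Soc. \textbf{140} (1999), no.~669.

\bibitem{Kob} J.~Koll\'ar, \emph{Rational curves on algebraic varieties}, Ergeb. Math.
Grenzgeb. (3), vol.~32, Springer, 1996.

\bibitem{KoMiMo} J.~Koll\'ar, Y.~Miyaoka and S.~Mori, \emph{Rational connectedness and
boundedness of Fano manifolds}, J. Differential Geom. \textbf{36} (1992), 765--779.

\bibitem{KM} J.~Koll\'ar and S.~Mori, \emph{Birational geometry of algebraic varieties},
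Cambridge Tracts in Math., vol.~134, Cambridge University Press, 1998.

\bibitem{Mo} S.~Mori, \emph{Threefolds whose canonical bundles are not numerically
effective}, Ann. of Math. \textbf{116} (1982), 133--176.

\bibitem{Wi} J.~A.~Wi\'sniewski, \emph{On contractions of extremal rays of Fano
manifolds}, J. Reine Angew. Math. \textbf{417} (1991), 141--157.

\bibitem{Xu} Z.~Xu, \emph{Free rational curves on singular Fano varieties}, preprint
(2026), arXiv:2611.30137.

\bibitem{Zh} Z.~Zhuang, \emph{Smooth rational curves on singular rational surfaces},
arXiv:1604.02166.

\end{thebibliography}

\end{document}
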